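\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true,citecolor=magenta,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\CAT}{\mathrm{CAT}}
\newcommand{\Out}{\mathrm{Out}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newtheorem{notation}[theorem]{Notation}

\title[Conjugacy separability and goodness of Artin groups]{Conjugacy separability and goodness of extra-large Artin groups via $J$-reflection groups}
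\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A dihedral Artin group whose generators are given finite order becomes a $J$-reflection group, hence a cyclic central extension of a triangle group. We use this structure to study the finite quotients of Artin groups of higher rank. We prove that every Artin group of extra-large type is hereditarily conjugacy separable and good in the sense of Serre. More generally, this holds as soon as all labels on triangles of the defining graph are at least $4$ and no square has all its labels equal to $2$. We deduce that outer automorphism groups of extra-large Artin groups of rank at least three are residually finite. The proof shows that killing large powers of the generators and of the dihedral Garside elements gives virtually special hyperbolic groups, and that conjugating elements can be lifted from these quotients.
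\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $\Gamma$ be a finite simplicial graph with vertex set $S$ and edge set $E$, in which every edge $e$ carries a label $m_e\geq 2$. The Artin group $A_\Gamma$ is generated by $S$, with one relation $sts\cdots=tst\cdots$ for each edge $e=\{s,t\}$, both sides having $m_e$ letters. We write $\Delta_e$ for the common value of the two sides. Following Appel and Schupp \cite{AS}, the group $A_\Gamma$ is of \textit{extra-large type} if all labels are at least $4$. Two classical properties express that a group $H$ is accurately described by its finite quotients:\\
$\bullet$ The group $H$ is \textit{conjugacy separable} if any two non-conjugate elements have non-conjugate images in some finite quotient. It is \textit{hereditarily} conjugacy separable if this holds for all its subgroups of finite index.\\
$\bullet$ The group $H$ is \textit{good} in the sense of Serre \cite{Serre} if the map to its profinite completion induces isomorphisms $H^i(\widehat H;M)\cong H^i(H;M)$ for all $i$ and all finite modules $M$.\\
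Neither property follows from residual finiteness. For Artin groups, the model result is the following:

\begin{theorem}[\cite{Minasyan} and \cite{Lorensen}]
If all labels of $\Gamma$ are equal to $2$, then $A_\Gamma$ is hereditarily conjugacy separable and good.
\end{theorem}

Much less is known for other labels. If $\Gamma$ is a tree, then $A_\Gamma$ is a link group \cite{Brunner}, so it is conjugacy separable by \cite{HWZ}. Goodness was proved by Marin for irreducible spherical types other than $E$, $F$ and $H$ \cite{Marin}, and recently by Rocha and Kochloukova for even Artin groups of type FC \cite{RK}. We are not aware of either property having been established for an extra-large Artin group whose graph contains a triangle.\medskip

In this article we prove both properties for the following class of graphs. It contains all graphs of extra-large type and all triangle-free graphs with labels at least $3$.

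\begin{definition}
The graph $\Gamma$ is \textbf{admissible} if every edge of every $3$-cycle has label at least $4$, and every $4$-cycle has an edge with label at least $3$.
\end{definition}

\begin{theorem}[Theorems \ref{HCS} and \ref{Good}]\label{Main}
If $\Gamma$ is admissible, then $A_\Gamma$ is hereditarily conjugacy separable and good. In particular, this holds for every Artin group of extra-large type.
\end{theorem}

\begin{corollary}[Corollary \ref{OutRF}]
Let $H$ be a subgroup of finite index in an Artin group of extra-large type with at least three generators. Then $\Out(H)$ is residually finite.
\end{corollary}

Our starting point is the theory of $J$-groups of Achar and Aubert \cite{AA}. Gobet \cite{Gobet} and Haladjian \cite{Hal} proved that toric reflection groups, and more generally $J$-reflection groups, are cyclic central extensions of rotation triangle groups, and they used this to classify them. A dihedral Artin group with generators of order $n$ is such a group. Killing the $n$-th power of $\Delta_e$ as well makes its centre finite. We do this on all edges at once:

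\begin{theorem}[Theorem \ref{Special}]\label{SpecialIntro}
Let $\Gamma$ be admissible and let $n\geq 12$ be even. The quotient $G_n$ of $A_\Gamma$ by the relations $s^n=1$ for $s\in S$ and $\Delta_e^n=1$ for $e\in E$ is hyperbolic and virtually special.
\end{theorem}

The closest earlier work is that of Goldman \cite{Goldman}. She also describes dihedral Shephard groups as central extensions, builds $\CAT(0)$ coset complexes for two-dimensional Shephard groups, and proves relative hyperbolicity in hyperbolic type. She deduces that $A_\Gamma$ is residually finite when $\Gamma$ is admissible and triangle-free. The idea of approximating $A_\Gamma$ by such quotients is taken from her paper, and Sections 2.2 and 2.3 are largely an adaptation of it to $G_n$. Hyperbolic quotients of Artin groups are also studied by Mangioni and Sisto \cite{MS}. For residual finiteness of three-generator Artin groups, see Jankiewicz \cite{Jan}.

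Two further ingredients are needed here. The first deals with triangles in $\Gamma$. It is an action of $G_n$ on a $\CAT(0)$ square complex built on the cosets of the subgroup generated by the $\Delta_e$, to which a theorem of Groves and Manning \cite{GM} applies. The second is a lifting theorem (Theorem \ref{Lift}). It says that for suitable $n$, every element of $G_n$ conjugating one given element of $A_\Gamma$ to another can be approximated by an element of $A_\Gamma$ doing the same. Our square complex is not available for triangles with a label $2$ or $3$, and we leave the following open:

\begin{question}
Is every two-dimensional Artin group conjugacy separable and good?
\end{question}

Section 2 is devoted to the groups $G_n$. We treat a single edge first, then the coset complexes, and then prove Theorem \ref{SpecialIntro}. In Section 3 we compare the coset complexes of $A_\Gamma$ and $G_n$, and prove Theorem \ref{Main}.

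\section{\texorpdfstring{$J$-quotients of Artin groups}{J-quotients of Artin groups}}

We begin by defining the groups $G_n$ and listing the results that we quote. We then describe their dihedral subgroups with the help of a hyperbolic tiling, and construct two complexes on which they act. The first one shows that they are hyperbolic, and the second one that they are virtually special.

\subsection{Definitions and preliminary results}

\begin{notation}
From now on $\Gamma$ is admissible and $A=A_\Gamma$. For $T\subset S$, the full subgraph $\Gamma_T$ spanned by $T$ is again admissible. For $e\in E$, let $A_e$ be the Artin group of the edge $e$. Let $\sigma_e$ be the permutation of the two vertices of $e$ which is trivial if $m_e$ is even and non-trivial if $m_e$ is odd. We have
\begin{equation}\label{Twist}
x\Delta_e=\Delta_e\,\sigma_e(x)\quad\text{for } x\in e.
\end{equation}
Finally, $\ell:A\to\Z$ is the morphism sending every element of $S$ to $1$.
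\end{notation}

\begin{definition}
Let $\cN$ be the set of even integers $n\geq 12$. For $n\in\cN$, the \textbf{$J$-quotient} $G_n=G_n(\Gamma)$ is the quotient of $A$ by the relations $s^n=1$ for $s\in S$ and $\Delta_e^n=1$ for $e\in E$. We write $\pi_n:A\to G_n$ for the projection, and $Q_{e,n}$ for the $J$-quotient of $A_e$. We also put $G_\infty=A$ and $Q_{e,\infty}=A_e$.\\
A statement holds \textbf{for $n$ sufficiently divisible} if it holds for all multiples $n$ of some $n_0\in\cN$.
\end{definition}

The morphism $\ell$ induces a morphism $G_n\to\Z/n$. A subset of a group is \textbf{separable} if it is closed in the profinite topology.

\begin{remark}\label{Factor}
Any morphism from $A$ to a finite group factors through $G_n$ for $n$ sufficiently divisible. The same holds for $A_e$ and $Q_{e,n}$. Thus, if $Y\subset A_e$ is separable and $u\in A_e\setminus Y$, then for $n$ sufficiently divisible the image of $u$ in $Q_{e,n}$ is not in the image of $Y$.
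\end{remark}

For a subgroup $L$ of a group $H$ and $g\in H$, we write $g^L=\{xgx^{-1}\mid x\in L\}$. The following criterion is well known (see \cite{Minasyan}).

\begin{lemma}\label{Criterion}
A group $H$ is hereditarily conjugacy separable if and only if $g^{H_0}$ is separable in $H$ for all $g\in H$ and all normal subgroups $H_0$ of finite index.
\end{lemma}

\begin{proof}
The set $g^{H_0}$ is the conjugacy class of $g$ in the finite index subgroup $\langle g\rangle H_0$, which gives one implication. Conversely, let $L$ have finite index and let $H_0$ be its normal core. Every conjugacy class of $L$ is a finite union of sets of the form $g^{H_0}$.
\end{proof}

A group is \textbf{virtually special} if some subgroup of finite index is the fundamental group of a compact special cube complex \cite{HW}. Finite groups, finitely generated virtually free groups and virtual surface groups are examples.

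\begin{theorem}[{\cite[Theorem D]{GM}}]\label{GMthm}
A hyperbolic group which acts cocompactly on a $\CAT(0)$ cube complex, with quasiconvex and virtually special cell stabilisers, is virtually special.
\end{theorem}

\begin{theorem}\label{SpecialFacts}
Let $G$ be a virtually special hyperbolic group.\\
(1) Every quasiconvex subgroup of $G$ is separable \cite{HW}.\\
(2) The group $G$ is hereditarily conjugacy separable \cite{MZ}.\\
(3) The group $G$ is good \cite{Schreve}.
\end{theorem}

The group $A_e$ is the group of the $(2,m_e)$ torus link. It has a subgroup of finite index of the form $F\times\Z$, with $F$ free of finite rank.

\begin{proposition}\label{DihedralFacts}
(1) Every product of finitely many finitely generated subgroups of $A_e$ is separable.\\
(2) The group $A_e$ is hereditarily conjugacy separable and good.
\end{proposition}

\begin{proof}
Point (1) is a theorem of You for $F\times \Z$ \cite{You}, and it passes to overgroups of finite index (see \cite[Section 2.2]{MM}). Every subgroup of finite index in $A_e$ is the fundamental group of a compact orientable $3$-manifold, so it is conjugacy separable by \cite{HWZ}. Finally, $F\times\Z$ is good, and goodness is invariant under commensurability \cite[I.2.6]{Serre}.
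\end{proof}

\subsection{The dihedral case}

In this subsection we fix an edge $e=\{s,t\}$ and $n\in\cN$, and we write $m$, $\Delta$, $\sigma$ and $Q$ for $m_e$, $\Delta_e$, $\sigma_e$ and $Q_{e,n}$. We denote by $W^+_{a,b,c}$ the rotation triangle group with parameters $a,b,c$.

\begin{theorem}[{\cite[Theorems 2.12 and 3.3]{Gobet}, \cite{Hal}; see also \cite[Section 3]{Goldman}}]\label{Central}
Assume $m\geq 3$ and let $W$ be the quotient of $A_e$ by $s^n=t^n=1$.\\
(1) If $m$ is odd, then $W$ is the $J$-reflection group $W(n,2,m)$. Its centre is generated by $z=\Delta^2$, and $W/\langle z\rangle\cong W^+_{n,2,m}$.\\
(2) If $m$ is even, then $W$ is the $J$-reflection group $W_n(n,n,m/2)$. Its centre is generated by $z=\Delta$, and $W/\langle z\rangle\cong W^+_{n,n,m/2}$.
\end{theorem}

\begin{remark}\label{Tiling}
We will use the following concrete form of Theorem \ref{Central}. Tile $\HH^2$ by regular $m$-gons, with $n$ tiles at each vertex, and let $\cT$ be the $1$-skeleton. Fix an edge $\varepsilon$ with ends $v_s$ and $v_t$, and let $r_x$ be the counterclockwise rotation by $2\pi/n$ about $v_x$. Setting $z=1$ in $W$ gives the standard presentation
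$$\langle s,\Delta\mid s^n=\Delta^2=(s\Delta)^m=1\rangle\quad\text{or}\quad\langle s,t\mid s^n=t^n=(st)^{m/2}=1\rangle,$$
according as $m$ is odd or even. Hence $x\mapsto r_x$ defines a cocompact action of $Q$ on the tiling, whose kernel is the finite group $\langle z\rangle$. The element $\Delta$ acts as the half-turn about the midpoint of $\varepsilon$ if $m$ is odd, and trivially if $m$ is even.
\end{remark}

\begin{definition}
For $n\in\cN\cup\{\infty\}$, the \textbf{coset graph} $\Lambda_{e,n}$ has vertex set $Q_{e,n}/\langle s\rangle\sqcup Q_{e,n}/\langle t\rangle$ and edge set $Q_{e,n}$, the edge $q$ joining $q\langle s\rangle$ to $q\langle t\rangle$.
\end{definition}

The graph $\Lambda_{e,\infty}$ has girth $2m$ by \cite[Lemma 6]{AS}. For finite $n$ we have the following:

\begin{proposition}\label{Local}
(1) The elements $s$, $t$ and $\Delta$ have order $n$ in $Q$, and $\Lambda_{e,n}$ has girth at least $2m$.\\
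(2) If $n\nmid k$, the closed edges $1$ and $\Delta^k$ of $\Lambda_{e,n}$ are at distance at least $m-1$.\\
(3) Let $x,y\in e$ and $u\in Q$. If $u^{-1}x^ku\in\langle y\rangle$ with $n\nmid k$, then $u\in\Delta^j\langle y\rangle$ for some $j$ such that $\sigma^j(x)=y$.\\
(4) The group $Q$ is finite or virtually a closed hyperbolic surface group.
\end{proposition}

\begin{proof}
If $m=2$, then $Q=(\Z/n)^2$, $\Delta=st$ and $\Lambda_{e,n}$ is complete bipartite, so all four points are immediate. Assume $m\geq3$.\\
\fbox{Short cycles of $\cT$:} Let a simple cycle of length $L$ enclose $F$ tiles and have $I$ vertices in its interior. Euler's formula gives $L=(m-2)F-2I+2$. Counting corners gives $12I\leq nI\leq mF$, so that
$$L\geq \frac{5m-12}{6}F+2.$$
If $F=1$ then $L=m$, and if $F\geq2$ the inequality gives $L\geq m$. Thus $\cT$ has girth $m$. Moreover, $L<2m$ forces $F<8$.\\
\fbox{(1)} For a closed path $\gamma$ in $\cT$, let $a(\gamma)$ be the sum over all tiles of the clockwise winding number of $\gamma$ around the tile. Let $\Theta\to\cT$ be the $n$-fold cyclic cover defined by $a$ modulo $n$. Let $\iota$ be the deck transformation obtained by going clockwise around a tile.

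A cycle of $\Theta$ of length less than $2m$ would project to a closed path of $\cT$ without backtracking. This path would be simple, since $\cT$ has girth $m$, so it would satisfy $0<|a|<8<n$. It therefore cannot lift to a closed path. Hence $\Theta$ has girth at least $2m$.

Orientation preserving symmetries of the tiling preserve $a$, so they lift to automorphisms of $\Theta$ commuting with $\iota$. Choose a lift $\tilde\varepsilon$ of $\varepsilon$, with ends $\tilde v_s$ and $\tilde v_t$, and let $\tilde r_x$ be the lift of $r_x$ fixing $\tilde v_x$. It has order $n$. The edges $\tilde\varepsilon,\tilde r_s\tilde\varepsilon,\tilde r_s\tilde r_t\tilde\varepsilon,\dots$ form a path which lifts the clockwise boundary of a tile, and the same is true with $s$ and $t$ exchanged. Thus the two alternating products of length $m$ in $\tilde r_s$ and $\tilde r_t$ both send $\tilde\varepsilon$ to $\iota\tilde\varepsilon$. They lift the same symmetry of $\cT$, so they are equal. As $n$ is even, their $n$-th power lifts the identity and fixes $\tilde\varepsilon$, so it is trivial.

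We obtain an action of $Q$ on $\Theta$ with $\Delta^k\tilde\varepsilon=\iota^k\tilde\varepsilon$. This gives the three orders. The map $\Lambda_{e,n}\to\Theta$ given by $q\mapsto q\tilde\varepsilon$ and $q\langle x\rangle\mapsto q\tilde v_x$ is locally injective, which gives the bound on the girth.\\
\fbox{(2)} Take a shortest path, of length $d$, between the two edges, and extend it by these edges. Its image in $\cT$ has no backtracking, and its first and last edges are both $\varepsilon$. Its first $d+1$ edges therefore contain a cycle, so $d+1\geq m$.\\
\fbox{(3)} Suppose first that $x\neq y$. If $m$ is even, the morphism $Q\to(\Z/n)^2$ counting $s$ and $t$ separately gives a contradiction. If $m$ is odd, we use \eqref{Twist} to replace $(x,u)$ by $(y,\Delta^{-1}u)$. We may thus assume that $x=y$. The non-trivial rotation $r_y^k$ fixes $uv_y$, so $uv_y=v_y$ and $u$ acts on $\HH^2$ as a power of $r_y$. By Remark \ref{Tiling}, we get $u\in\langle z\rangle\langle y\rangle$.\\
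\fbox{(4)} By Remark \ref{Tiling}, a subgroup of finite index in $Q$ is a central extension of a closed orientable hyperbolic surface group by $\Z/N$ for some $N$. The class of this extension vanishes on any subgroup of index $N$ of the surface group.
\end{proof}

\subsection{Coset complexes}

We now introduce the analogue for $G_n$ of the modified Deligne complex of Charney and Davis \cite{CD}. The piecewise hyperbolic metric below follows Charney and Crisp \cite{CC}.

Let $K$ be the geometric realisation of the poset formed by $\emptyset$, the singletons of $S$ and the edges of $\Gamma$. Denote its vertices by $o$, $p_s$ and $p_e$. For $n\in\cN\cup\{\infty\}$, attach to these vertices the groups $1$, $\langle s\rangle$ and $Q_{e,n}$, where $s$ has order $n$. By Proposition \ref{Local}(1) this is a simple complex of groups, and its direct limit is $G_n$.

\begin{definition}
The \textbf{coset complex} $X_n=X_n(\Gamma)$ is the development of this complex of groups with respect to $G_n$. The translates of $o$, $p_s$ and $p_e$ are called \textbf{centres}, \textbf{panel vertices} and \textbf{apices}. The translates of the edges $[p_s,p_e]$ are called \textbf{singular edges}.
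\end{definition}

We give each triangle $(o,p_s,p_e)$ a right angle at $p_s$, an angle $\alpha_e/2$ at $p_e$, an angle $\beta_e/2$ at $o$, and a side $[o,p_s]$ of length $\delta$. We do so in two ways:\\
$\bullet$ In the \textbf{Euclidean metric}, $\delta=1$, $\alpha_e=\pi/2$ if $m_e=2$, $\alpha_e=\pi/3$ if $m_e\geq 3$, and $\beta_e=\pi-\alpha_e$.\\
$\bullet$ In the \textbf{hyperbolic metric}, the triangles are hyperbolic and $\alpha_e=\pi/m_e$. Then $\beta_e$ tends to $\pi-\pi/m_e$ as $\delta\to0$. By admissibility, the sum of the numbers $\pi-\pi/m_e$ along any cycle of $\Gamma$ exceeds $2\pi$. We fix $\delta$ so small that the same holds for the $\beta_e$.

\begin{proposition}\label{CAT}
Let $n\in\cN\cup\{\infty\}$. The local groups embed in $G_n$. The complex $X_n$ is $\CAT(0)$ for the Euclidean metric and $\CAT(-1)$ for the hyperbolic metric.
\end{proposition}

\begin{proof}
The links in the local developments are the following.\\
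$\bullet$ At $o$, the link is $\Gamma$, the edge $e$ having length $\beta_e$.\\
$\bullet$ At $p_s$, it is the complete bipartite graph between $\langle s\rangle$ and the edges of $\Gamma$ containing $s$, with edges of length $\pi/2$.\\
$\bullet$ At $p_e$, it is $\Lambda_{e,n}$, with edges of length $\alpha_e\geq\pi/m_e$.\\
By admissibility and Proposition \ref{Local}(1), no link contains a cycle shorter than $2\pi$. Since $K$ is a cone, \cite[Theorem II.12.28]{BH} applies.
\end{proof}

\begin{remark}\label{Stabilisers}
The complex $K$ is a strict fundamental domain for $G_n$ in $X_n$. The stabiliser of a point which is not an apex is trivial or conjugate to some $\langle s\rangle$. It is non-trivial only at panel vertices and on singular edges.
\end{remark}

\begin{proposition}\label{Hyp}
Let $n\in\cN$.\\
(1) The group $G_n$ is hyperbolic.\\
(2) For every $T\subset S$, the natural morphism $G_n(\Gamma_T)\to G_n$ is injective and its image is quasiconvex.
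\end{proposition}

\begin{proof}
\fbox{(1)} We use the hyperbolic metric. Let $\eta>0$ be such that every triangle has angle sum at most $\pi-\eta$. A circuit of length $L$ in the $1$-skeleton bounds a reduced disc diagram, in which the angle around every interior vertex is at least $2\pi$. By the combinatorial Gauss--Bonnet formula, the diagram has at most $\pi L/\eta$ triangles. Since the circuit is embedded, the diagram is a topological disc, so its triangles are connected through edges.

Each edge of $X_n$ lies in finitely many triangles, because $n$ is finite. Hence each edge lies in finitely many circuits of length $L$, that is, the $1$-skeleton is fine. It is also hyperbolic, being quasi-isometric to $X_n$. There are finitely many orbits of edges, and edge stabilisers are finite. Thus $G_n$ is hyperbolic relative to those groups $Q_{e,n}$ which are infinite \cite{Bowditch}. These are hyperbolic by Proposition \ref{Local}(4), so $G_n$ is hyperbolic by \cite[Corollary 2.41]{Osin}.\\
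\fbox{(2)} We use the Euclidean metric. Consider the equivariant map $X_n(\Gamma_T)\to X_n$. On the link of an apex it is an isomorphism. On the link of any other vertex, it is the inclusion of a full subgraph in a graph whose edges have length at least $\pi/2$. A path of length less than $\pi$ between points of such a subgraph stays in it. The map is therefore a local isometry, hence an isometric embedding \cite[Proposition II.4.14]{BH}. As $G_n(\Gamma_T)$ acts freely on centres, it embeds in $G_n$.

Let $X_T$ be the image, which is closed and convex. Let $U$ be the union of the open balls of a small fixed radius about the apices of $X_n$. Each of these balls is contained in $X_T$ or disjoint from it. The nearest point projection to $X_T$ never sends a point outside $X_T$ to an interior point of $X_T$. It therefore restricts to a retraction $X_n\setminus U\to X_T\setminus U$ which does not increase lengths of paths. Thus $X_T\setminus U$ is isometrically embedded in $X_n\setminus U$ for the length metrics.

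Both spaces are locally finite complexes, and they are connected because the graphs $\Lambda_{e,n}$ are. The groups $G_n(\Gamma_T)$ and $G_n$ act on them properly and cocompactly. Hence $G_n(\Gamma_T)$ is undistorted in $G_n$, so it is quasiconvex.
\end{proof}

\subsection{\texorpdfstring{Virtual specialness of $J$-quotients}{Virtual specialness of J-quotients}}

Here is the main result of this section:

\begin{theorem}\label{Special}
For every $n\in\cN$, the group $G_n$ is hyperbolic and virtually special.
\end{theorem}

\begin{example}
Let $\Gamma$ be a triangle with labels $4,4,5$ and let $n=12$. The three elements $\Delta_e$ generate a subgroup $B\cong\Z/12*\Z/12*\Z/12$. We will see that $G_{12}/B$ is the vertex set of a simply connected complex made of squares, pentagons and $12$-gons, all of whose vertex links are simple bipartite graphs.
\end{example}

The essential case is that of a complete graph, which takes three lemmas. In these lemmas, $\Gamma$ is complete with at least three vertices, so all labels are at least $4$. We write $G=G_n$, and $B$ for the subgroup of $G$ generated by the elements $\Delta_e$.

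\begin{lemma}\label{FreeProduct}
The group $B$ is the free product of the groups $\langle\Delta_e\rangle\cong\Z/n$. It is quasiconvex in $G$, and $B\cap\langle s\rangle=1$ for all $s\in S$.
\end{lemma}

\begin{proof}
We use the Euclidean metric, for which $\alpha_e=\pi/3$ and $\beta_e=2\pi/3$. For distinct $e,f\in E$, let $\gamma(e,f)$ be the edge path $(p_e,p_s,p_f)$ if $e\cap f=\{s\}$, and the edge path $(p_e,o,p_f)$ if $e\cap f=\emptyset$. The angle at the middle vertex is $\pi$ in the first case and at least $4\pi/3$ in the second. The direction of $\gamma(e,f)$ at $p_e$ lies in the closed edge $1$ of $\Lambda_{e,n}$, and similarly at $p_f$.

Let $b=\Delta_{e_1}^{k_1}\cdots\Delta_{e_r}^{k_r}$, with $r\geq1$, $e_i\neq e_{i+1}$ and $n\nmid k_i$. Let $b_i$ be the product of the first $i$ factors. Concatenate the paths
$$[o,p_{e_1}],\quad b_1\gamma(e_1,e_2),\quad\dots,\quad b_{r-1}\gamma(e_{r-1},e_r),\quad b_r[p_{e_r},o].$$
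By Proposition \ref{Local}(2), the angle at the $i$-th apex is at least $(m_{e_i}-1)\pi/3\geq\pi$. So this path is the geodesic from $o$ to $bo$, and its length is at least $r$. It follows that $b\neq1$, that $B$ is the stated free product, and that the orbit map $B\to X_n$ is a quasi-isometric embedding. The orbit map $G\to X_n$ is Lipschitz, so $B$ is undistorted in $G$.

Finally, if $s^k\neq 1$, the geodesic from $o$ to $s^ko$ is $(o,p_s,s^ko)$. It contains no apex, so $s^k\notin B$.
\end{proof}

We now construct a polygonal complex $C$ with vertex set $G/B$. On $G\times S$ and on $G\times S\times S$, consider the equivalence relations generated respectively by the moves
\begin{align}
(g,s)&\sim(g\Delta_e,\sigma_e(s)) &&\text{for } s\in e,\label{Move1}\\
(g,s,t)&\sim(g\Delta_e,\sigma_e(s),\sigma_e(t)) &&\text{for } s,t\in e.\label{Move2}
\end{align}
The case $s=t$ is allowed in \eqref{Move2}. Denote the classes by $[g,s]$ and $[g,s,t]$. Equation \eqref{Twist} shows that the following definitions do not depend on representatives.\\
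$\bullet$ The \textbf{edges} of $C$ are the classes $[g,s]$. The edge $[g,s]$ is oriented from $gB$ to $gsB$.\\
$\bullet$ The \textbf{corners} are the classes $[g,s,t]$. The corner $[g,s,t]$ is located at $gB$. Its incoming edge is $[gs^{-1},s]$ and its outgoing edge is $[g,t]$.\\
$\bullet$ The permutation $\rho$ of the set of corners is given by $\rho[g,s,t]=[gt,t,s]$. The outgoing edge of a corner $c$ is the incoming edge of $\rho(c)$.

The orbit of $[g,s,s]$ under $\rho$ has exactly $n$ elements, because $B\cap\langle s\rangle=1$. If $e=\{s,t\}$ is an edge, the orbit of $[g,s,t]$ has exactly $m_e$ elements. Indeed, $\rho^{m_e}[g,s,t]=[g\Delta_e,\sigma_e(s),\sigma_e(t)]=[g,s,t]$. For $0<k<m_e$, the alternating word $tst\cdots$ of length $k$ is not in $\langle\Delta_e\rangle$, since it sends the edge $\varepsilon$ of Remark \ref{Tiling} to another side of a tile.

For each orbit of $\rho$, we attach one polygon along the closed path formed by the successive outgoing edges. This defines $C$. Every polygon has at least four sides, and $G$ acts on $C$ by left multiplication, with finitely many orbits of cells.

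\begin{lemma}\label{Square}
The complex $C$ is simply connected and its vertex links are simple bipartite graphs. Consequently, joining the centre of each polygon to the midpoints of its sides turns $C$ into a $\CAT(0)$ square complex.
\end{lemma}

\begin{proof}
\fbox{Simple connectedness:} Present $G$ with generators $S\cup\{\Delta_e\}_{e\in E}$ and relators $s^n$, $\Delta_e^n$, $\Delta_e^{-1}sts\cdots$ and $\Delta_e^{-1}tst\cdots$. A word read from $g\in G$ determines an edge path starting at $gB$, as follows. If the current element is $h$, the letter $s$ traverses $[h,s]$, the letter $s^{-1}$ traverses $[hs^{-1},s]$ backwards, and the letters $\Delta_e^{\pm1}$ do not move.

Since the $\Delta_e$ generate $B$, the complex $C$ is connected and every edge loop at $B$ comes from a word which is trivial in $G$. Free reduction does not change the homotopy class of the path. A relator, read from any element, gives a constant path or the boundary of a polygon. Hence every loop is null-homotopic.\\
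\fbox{Links:} The edges of the link of a vertex are the corners located there. Each of them joins the end of an incoming edge to the start of an outgoing edge, so the link is bipartite. Suppose that $[g,s,t]$ and $[g',s',t']$ have the same incoming edge and the same outgoing edge. By \eqref{Twist}, the bijection $(g,s)\mapsto(gs^{-1},s)$ commutes with the moves \eqref{Move1}. Thus $(g,s)\sim(g',s')$ and $(g,t)\sim(g',t')$.

Say that a word $\Delta_{e_1}^{k_1}\cdots\Delta_{e_r}^{k_r}$ \textit{carries} $s$ to $s'$ if there are $s=s_0,s_1,\dots,s_r=s'$ with $s_{i-1}\in e_i$ and $s_i=\sigma_{e_i}^{k_i}(s_{i-1})$. This property is preserved when we merge two consecutive factors with the same edge. It is also preserved when we delete a factor whose exponent is divisible by $n$, because $n$ is even. Therefore the normal form of $g^{-1}g'$ in the free product $B$ carries $s$ to $s'$, and also carries $t$ to $t'$. This single word gives a sequence of moves \eqref{Move2} from $(g,s,t)$ to $(g',s',t')$. The two corners are equal, so the link is simple.\\
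\fbox{Subdivision:} The links of the old vertices are unchanged. The link of the midpoint of an edge is complete bipartite, and the link of the centre of a polygon is a cycle of length at least $4$. All links have girth at least $4$, so Gromov's link condition holds.
\end{proof}

\begin{lemma}\label{Complete}
The group $G$ is virtually special.
\end{lemma}

\begin{proof}
The stabilisers of the vertices of $C$ are the conjugates of $B$. The stabiliser $L_s$ of the edge $[1,s]$ is the subgroup of $B$ formed by the words carrying $s$ to $s$. It is the image of the fundamental group of a finite graph, namely the graph with vertex set $S$ and one edge from $x$ to $\sigma_e(x)$ for each $e\in E$ and $x\in e$. So $L_s$ is finitely generated.

The stabiliser of the corner $[1,s,s]$ is $L_s$, and the stabiliser of $[1,s,t]$ is finite if $s\neq t$. The stabiliser of a polygon contains the stabiliser of each of its corners with finite index. Hence every cell stabiliser of the square complex is finite or commensurable to a conjugate of $B$ or of some $L_s$.

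The group $B$ is virtually free, so its finitely generated subgroups are virtually free and quasiconvex in $B$. By Lemma \ref{FreeProduct} they are quasiconvex in $G$. We conclude by Proposition \ref{Hyp}(1), Lemma \ref{Square} and Theorem \ref{GMthm}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Special}]
Hyperbolicity is Proposition \ref{Hyp}(1). We prove virtual specialness by induction on $|S|$. If $\Gamma$ is complete, then either $G_n$ is cyclic, or Proposition \ref{Local}(4) applies, or Lemma \ref{Complete} applies. Otherwise, choose distinct non-adjacent vertices $s$ and $t$. The presentations and Proposition \ref{Hyp}(2) give
$$G_n=G_n(\Gamma_{S\setminus\{s\}})*_{G_n(\Gamma_{S\setminus\{s,t\}})}G_n(\Gamma_{S\setminus\{t\}}).$$
The three subgroups are quasiconvex by Proposition \ref{Hyp}(2), and virtually special by induction. Apply Theorem \ref{GMthm} to the Bass--Serre tree.
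\end{proof}

\section{Profinite properties of Artin groups}

By Theorems \ref{SpecialFacts} and \ref{Special}, the groups $G_n$ are hereditarily conjugacy separable and good. These properties do not pass formally to $A$. We transfer them by comparing $X_\infty$ with $X_n$.

\subsection{\texorpdfstring{Lifting from $J$-quotients}{Lifting from J-quotients}}

Throughout this section we use the hyperbolic metric. For $n\in\cN$ we have $X_n=X_\infty/\ker\pi_n$, and the projection is an isometry on each simplex. A bar denotes the image in $G_n$ or in $X_n$.

\begin{remark}\label{Orbits}
Both actions have $K$ as a strict fundamental domain. Thus two points of $X_\infty$ are in the same $A$-orbit if and only if their images are in the same $G_n$-orbit. Moreover, the stabiliser of $\bar p$ is the image of the stabiliser of $p$. The same statements hold for directions.
\end{remark}

\begin{lemma}\label{Geodesics}
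Every geodesic segment of $X_\infty$ embeds isometrically in $X_n$ for $n$ sufficiently divisible. In particular, two given distinct points have distinct images for $n$ sufficiently divisible.
\end{lemma}

\begin{proof}
A geodesic segment is a finite concatenation of segments contained in simplices, meeting at angles at least $\pi$ \cite[Chapter I.7]{BH}. Local geodesics of $X_n$ are geodesics. So it suffices to show that the distance between two given points in the link of a point $p\in X_\infty$ is preserved for $n$ sufficiently divisible.

If $p$ has trivial stabiliser, its link maps isomorphically. If its stabiliser is conjugate to $\langle s\rangle$, we only need finitely many given powers of $s$ to remain distinct.

Suppose now that $p=p_e$. Two vertices $u\langle x\rangle$ and $u'\langle y\rangle$ of a coset graph are at distance at most $d$ if and only if $u^{-1}u'$ lies in an alternating product $\langle x\rangle\cdots\langle y\rangle$ with at most $d+1$ factors. These products are separable in $A_e$ by Proposition \ref{DihedralFacts}(1). By Remark \ref{Factor}, the distances between finitely many given vertices of $\Lambda_{e,\infty}$ are preserved in $\Lambda_{e,n}$ for $n$ sufficiently divisible. The graphs are simple, so the same follows for points on edges.
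\end{proof}

The next lemma is the analogue for $G_n$ of the known description of normalisers of standard generators (see \cite{CMV}). It holds for every $n\in\cN$.

\begin{lemma}\label{Generators}
Let $s,t\in S$ and $y\in G_n$. Assume that $y^{-1}s^ky\in\langle t\rangle$ with $n\nmid k$. Then $y=\bar x$ for some $x\in A$ such that $x^{-1}sx=t$. In particular, if a non-trivial power of $s$ fixes a point of $X_n$ which is not an apex, then $s$ fixes this point.
\end{lemma}

\begin{proof}
The element $s^k$ fixes $p_s$ and $yp_t$, hence the geodesic joining them. By Remark \ref{Stabilisers}, this geodesic is a path of singular edges. We show by induction that its $i$-th panel vertex can be written $\bar x_ip_{s_i}$, with $x_i\in A$ and $x_i^{-1}sx_i=s_i$. We start with $x_0=1$ and $s_0=s$.

The apex following $\bar x_ip_{s_i}$ is $\bar x_ip_e$ for some edge $e$ containing $s_i$. The next panel vertex is $\bar x_iup_{s_{i+1}}$ with $u\in Q_{e,n}$ and $s_{i+1}\in e$. It is fixed by $s^k$, so $u^{-1}s_i^ku\in\langle s_{i+1}\rangle$. Proposition \ref{Local}(3) gives $u\in\Delta_e^j\langle s_{i+1}\rangle$ with $\sigma_e^j(s_i)=s_{i+1}$. By \eqref{Twist}, we can take $x_{i+1}=x_i\Delta_e^j$.

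At the last panel vertex we have $s_r=t$ and $y\in\bar x_r\langle t\rangle$, which gives the first statement. The second one follows from Remark \ref{Stabilisers}.
\end{proof}

\begin{lemma}\label{Segments}
Let $\gamma,\gamma':[0,L]\to X_\infty$ be geodesics, with $L>0$. For $n$ sufficiently divisible, every $y\in G_n$ such that $y\bar\gamma=\bar\gamma'$ is the image of some $x\in A$ such that $x\gamma=\gamma'$.
\end{lemma}

\begin{proof}
We may discard any case in which no such $y$ exists for $n$ sufficiently divisible. All the conditions imposed on $n$ below depend only on $\gamma$ and $\gamma'$.

Choose $\tau$ such that $p=\gamma(\tau)$ is not an apex. By Remark \ref{Orbits}, we may assume that $\gamma'(\tau)$ is in the orbit of $p$. After translating $\gamma$ and $\gamma'$, we have $\gamma'(\tau)=p\in K$. The stabiliser of $p$ is $\langle w\rangle$ with $w\in S\cup\{1\}$, and $y=\bar w^k$ for some $k$.\\
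\fbox{Case 1: $w$ fixes $\gamma$ pointwise.} Then $\bar\gamma'=y\bar\gamma=\bar\gamma$. By Lemma \ref{Geodesics} applied to the endpoints, we may assume that $\gamma'=\gamma$. Take $x=w^k$.\\
\fbox{Case 2: $w=s$ does not fix $\gamma$ pointwise.} The points of $\gamma$ fixed by $s$ form a closed interval containing $p$. Let $q=\gamma(\tau')$ be an end of this interval beyond which $\gamma$ continues, and let $\xi$ be the direction in which it continues. Since $y$ fixes $\bar q$, Lemma \ref{Geodesics} allows us to assume that $\gamma'(\tau')=q$. Let $\xi'$ be the corresponding direction of $\gamma'$, so that $s^k\bar\xi=\bar\xi'$.

Let $H$ and $H_\xi$ be the stabilisers of $q$ and $\xi$ in $A$. The group $H$ is conjugate to some $\langle t\rangle$ or $A_e$, and $H_\xi$ is trivial or cyclic. By Remark \ref{Orbits}, we may assume that $\xi'=u\xi$ with $u\in H$. Then $\bar u$ lies in the image of $\langle s\rangle H_\xi$. This set is separable in $H$ by Proposition \ref{DihedralFacts}(1), or trivially if $H$ is cyclic. The image of $H$ in $G_n$ is a copy of $\Z/n$ or of $Q_{e,n}$, by Proposition \ref{CAT}. So by Remark \ref{Factor} we may assume that $u\in\langle s\rangle H_\xi$. In other words, $\xi'=s^j\xi$ for an integer $j$ independent of $n$.

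The element $s^{k-j}$ now fixes $\bar\xi$, so it fixes the simplex into which $\bar\xi$ points. Fix a point $q_1$ of $\gamma$ just beyond $q$, in the interior of the simplex into which $\xi$ points. It is not an apex, and $sq_1\neq q_1$. For $n$ sufficiently divisible we have $s\bar q_1\neq\bar q_1$, by Lemma \ref{Geodesics}. As $s^{k-j}$ fixes $\bar q_1$, Lemma \ref{Generators} gives $s^{k-j}=1$ in $G_n$.

Thus $y$ is the image of $s^j$, and $s^j\gamma$ and $\gamma'$ have the same image in $X_n$. By Lemma \ref{Geodesics} once more, we may assume that $s^j\gamma=\gamma'$. Take $x=s^j$.
\end{proof}

\subsection{Conjugacy separability}

\begin{theorem}\label{HCS}
The group $A$ is hereditarily conjugacy separable.
\end{theorem}

We first record a consequence.

\begin{corollary}\label{OutRF}
Assume that all labels are at least $4$ and that $|S|\geq3$. For every subgroup $H$ of finite index in $A$, the group $\Out(H)$ is residually finite.
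\end{corollary}

\begin{proof}
The group $A$ is irreducible and two-dimensional of rank at least three. It is therefore torsion-free \cite{CD} and acylindrically hyperbolic \cite{Vaskou}, and so is $H$. By \cite{AMS}, an automorphism of $H$ preserving every conjugacy class is then inner. Grossman \cite{Grossman} proved that a finitely generated conjugacy separable group with this property has a residually finite outer automorphism group.
\end{proof}

Theorem \ref{HCS} will follow from the next statement.

\begin{theorem}\label{Lift}
Let $g,h\in A$ and let $A_0$ be a normal subgroup of finite index in $A$. For $n$ sufficiently divisible, we have $\ker\pi_n\subset A_0$, and for every $y\in G_n$ such that $y\bar gy^{-1}=\bar h$ there is $x\in A$ such that
$$xgx^{-1}=h\qquad\text{and}\qquad\bar x\in y\bar A_0.$$
\end{theorem}

By \cite{Bridson}, every element of $A$ either fixes a point of $X_\infty$ or translates a geodesic line. In a $\CAT(-1)$ space such an axis is unique. We say that $g\in A$ is of \textbf{type I} if it has an axis, of \textbf{type II} if it is conjugate to a power of an element of $S$, and of \textbf{type III} otherwise. By Remark \ref{Stabilisers}, an element of type III fixes an apex, so it is conjugate into some $A_e$.

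\begin{lemma}\label{Types}
Let $g\in A$. For $n$ sufficiently divisible, the following hold:\\
(1) If $g$ is of type I, its axis embeds isometrically in $X_n$, and the image is the axis of $\bar g$.\\
(2) If $g$ is of type II, then $\bar g$ fixes a point which is not an apex.\\
(3) If $g\in A_e$ is of type III, then $p_e$ is the only fixed point of $\bar g$.
\end{lemma}

\begin{proof}
For (1), apply Lemma \ref{Geodesics} to a segment of the axis whose length is twice the translation length. By periodicity, the image of the axis is a local geodesic, hence a geodesic, and $\bar g$ translates it. Point (2) is clear.

For (3), write $e=\{s,t\}$ and $k=\ell(g)$. The element $g$ is not conjugate in $A_e$ to $s^k$ or $t^k$. By Proposition \ref{DihedralFacts}(2) and Remark \ref{Factor}, the same holds in $Q_{e,n}$ for $n$ sufficiently divisible. Since $\ell$ is defined modulo $n$ on $Q_{e,n}$, the element $\bar g$ is not conjugate there to any power of $s$ or $t$. So it fixes no direction at $p_e$. Its fixed set is convex, hence reduced to $p_e$.
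\end{proof}

\begin{proof}[Proof of Theorem \ref{Lift}]
The inclusion $\ker\pi_n\subset A_0$ comes from Remark \ref{Factor}. The rest of the statement is unchanged if $g$ and $h$ are replaced by conjugates, because $A_0$ is normal. If $\ell(g)\neq\ell(h)$, no $y$ exists for large $n$. If $g$ and $h$ have different types, no $y$ exists for $n$ sufficiently divisible, by Lemma \ref{Types}. We thus assume that $\ell(g)=\ell(h)$ and that the types agree.\\
\fbox{Type I:} Let $c_g,c_h:\R\to X_\infty$ be the axes, parametrised by arc length in the direction of translation. By Lemma \ref{Types}(1) and uniqueness of axes, we may assume that $g$ and $h$ have the same translation length $\lambda$, and there is $a\in\R$ such that $y\bar c_g(\tau)=\bar c_h(\tau+a)$ for all $\tau$. Multiplying $y$ on the left by a power of $\bar h$ does not affect the conclusion, so we may assume that $0\leq a<\lambda$.

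By Remark \ref{Orbits}, the point $c_h(a)$ is in the orbit of $c_g(0)$. The segment $c_h([0,\lambda])$ is contained in finitely many simplices, and each simplex contains at most one point of this orbit. Hence $a$ belongs to a finite set which does not depend on $n$ or $y$.

Apply Lemma \ref{Segments} to each of the finitely many pairs $\gamma(\tau)=c_g(\tau)$, $\gamma'(\tau)=c_h(\tau+a)$, where $\tau\in[0,2\lambda]$. For $n$ sufficiently divisible, we obtain $x\in A$ with $\bar x=y$ and $x\gamma=\gamma'$. For $\tau\in[0,\lambda]$ we then have
$$xg\,c_g(\tau)=c_h(\tau+\lambda+a)=hx\,c_g(\tau).$$
So $(xg)^{-1}hx$ fixes a point which is not an apex. By Remark \ref{Stabilisers}, it is conjugate to a power of a generator. Its image under $\ell$ is $0$, so it is trivial. Thus $xgx^{-1}=h$.\\
\fbox{Type II:} We may assume that $g=s^k$ and $h=t^k$ with $s,t\in S$. If $k=0$, any lift $x$ of $y$ is suitable. Otherwise take $n>|k|$. We have $y^{-1}t^ky\in\langle s\rangle$, so Lemma \ref{Generators} gives a lift $x$ of $y$ with $x^{-1}tx=s$. Thus $xgx^{-1}=h$.\\
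\fbox{Type III:} We may assume that $g\in A_e$ and $h\in A_f$. By Lemma \ref{Types}(3) we have $yp_e=p_f$, so $e=f$ and $y\in Q_{e,n}$. Let $H_0=A_0\cap A_e$, and let $R$ be a finite set of representatives for $A_e/H_0$.

For each $r\in R$, the set $rg^{H_0}r^{-1}$ is separable in $A_e$, by Proposition \ref{DihedralFacts}(2) and Lemma \ref{Criterion}. By Remark \ref{Factor}, for $n$ sufficiently divisible, $h$ belongs to one of these sets as soon as $\bar h$ belongs to its image. Choose $r\in R$ with $y\in\bar r\bar H_0$. Then $\bar h$ lies in the image of $rg^{H_0}r^{-1}$, so $h=xgx^{-1}$ for some $x\in rH_0$. This element satisfies $\bar x\in y\bar A_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{HCS}]
Let $A_0$ be a normal subgroup of finite index in $A$, and let $g,h\in A$ with $h\notin g^{A_0}$. Choose $n$ as in Theorem \ref{Lift}. If we had $\bar h=y\bar gy^{-1}$ with $y\in\bar A_0$, we would get $x\in A$ with $xgx^{-1}=h$ and $\bar x\in\bar A_0$. Since $\ker\pi_n\subset A_0$, this would give $x\in A_0$, a contradiction.

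Hence $\bar h\notin\bar g^{\bar A_0}$. The latter set is separable in $G_n$, by Theorem \ref{Special}, Theorem \ref{SpecialFacts}(2) and Lemma \ref{Criterion}. So some finite quotient of $A$ separates $h$ from $g^{A_0}$. We conclude by Lemma \ref{Criterion}.
\end{proof}

\subsection{Goodness}

\begin{theorem}\label{Good}
The group $A$ is good.
\end{theorem}

\begin{corollary}
The profinite completion $\widehat A$ has cohomological dimension at most $2$. In particular, it is torsion-free.
\end{corollary}

\begin{proof}
The group $A$ has cohomological dimension at most $2$ by \cite{CD}.
\end{proof}

We use Serre's criterion \cite[I.2.6]{Serre} in the following form. A group $H$ is good if and only if
$$\varinjlim_{H_0}H^i(H_0;\F_p)=0\quad\text{for all primes $p$ and all $i\geq1$,}$$
where $H_0$ runs over the normal subgroups of finite index in $H$. We say that a subgroup $L$ of $H$ \textbf{inherits its profinite topology} if every subgroup of finite index in $L$ contains $L\cap H_0$ for some such $H_0$.

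\begin{lemma}\label{Spectral}
Let $H$ act cocompactly and without inversion on a contractible simplicial complex $Z$. Assume that every simplex stabiliser is good and inherits its profinite topology. Then, for all $i$ and $p$,
$$\varinjlim_{H_0}H^i(H_0;\F_p)\cong\varinjlim_{H_0}H^i(Z/H_0;\F_p).$$
\end{lemma}

\begin{proof}
For each $H_0$ we have the equivariant spectral sequence \cite[Chapter VII]{Brown}
$$E_1^{ij}=\bigoplus_{c}H^j(H_0\cap H_c;\F_p)\Longrightarrow H^{i+j}(H_0;\F_p).$$
Here $c$ runs over representatives of the finitely many $H_0$-orbits of $i$-simplices, and $H_c$ is the stabiliser of $c$. This spectral sequence is natural under restriction, and its row $j=0$ is the cochain complex of $Z/H_0$.

Let $j\geq1$. Since $H_c$ is good, a class in $H^j(H_0\cap H_c;\F_p)$ vanishes on a subgroup of finite index. It therefore vanishes on $H_1\cap H_c$ for some normal subgroup $H_1\subset H_0$ of finite index in $H$. As $H_1$ is normal, the class restricts to zero at all the $H_0$-translates of $c$. So the rows $j\geq1$ vanish in the direct limit. The result follows because direct limits are exact.
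\end{proof}

\begin{proof}[Proof of Theorem \ref{Good}]
\fbox{The action of $G_n$ on $X_n$:} Let $n\in\cN$. The simplex stabilisers are finite or virtual surface groups, so they are good. They are quasiconvex by Proposition \ref{Hyp}(2). Their subgroups of finite index are thus separable in $G_n$, by Theorems \ref{Special} and \ref{SpecialFacts}(1), so the stabilisers inherit their profinite topology. Since $G_n$ is good by Theorem \ref{SpecialFacts}(3), Lemma \ref{Spectral} gives
\begin{equation}\label{Vanish}
\varinjlim_{H_0\lhd G_n}H^i(X_n/H_0;\F_p)=0\quad\text{for all } i\geq1.
\end{equation}
\fbox{The action of $A$ on $X_\infty$:} The simplex stabilisers are trivial or conjugate to some $\langle s\rangle$ or $A_e$. They are good by Proposition \ref{DihedralFacts}(2). By Remark \ref{Factor}, a subgroup of finite index in $A_e$ is the preimage of a subgroup of finite index in $Q_{e,n}$, for some $n$. As $Q_{e,n}$ embeds in $G_n$ and inherits its profinite topology from $G_n$, the group $A_e$ inherits its profinite topology from $A$. The same argument applies to $\langle s\rangle$. So Lemma \ref{Spectral} applies to this action too.

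Let $A_0$ be a normal subgroup of finite index in $A$, and let $\omega\in H^i(X_\infty/A_0;\F_p)$ with $i\geq1$. Choose $n$ such that $\ker\pi_n\subset A_0$. Then $X_\infty/A_0=X_n/\bar A_0$. By \eqref{Vanish}, there is a normal subgroup $H_0\subset\bar A_0$ of finite index in $G_n$ such that $\omega$ pulls back to zero on $X_n/H_0=X_\infty/\pi_n^{-1}(H_0)$. The right-hand side of Lemma \ref{Spectral} thus vanishes for $A$, and Serre's criterion shows that $A$ is good.
\end{proof}

\end{document}
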